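\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill\rule[-1mm]{3mm}{3mm}\medskip}

\begin{document}

\title{\bf Limit shape and width of the interface for one-dimensional ballistic deposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For ballistic deposition (BD) on $\Z$, with nearest or next-nearest neighbour sticking, we prove that the limit shape of the cluster grown from a seed is strictly concave and continuously differentiable. Equivalently, the growth velocity is a $C^1$ function of the tilt of the substrate, and is strictly convex wherever its derivative is below the speed of lateral growth in absolute value. The proof rests on estimates for the width of the interface. At every tilt the width at time $t$ is at least $t^{1/4}$, up to logarithmic factors. In the range of strict convexity, which includes the flat substrate, height differences are at most diffusive up to a factor $t^{o(1)}$, the width is bounded above in terms of the curvature of the velocity, and the interface converges to a stationary state.
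\end{abstract}

\section{Introduction}

In {\em ballistic deposition} (BD), particles drop vertically at random positions and freeze where they first touch the deposit. It is one of the models for which the scaling theories of Family and Vicsek \cite{FV} and of Kardar, Parisi and Zhang \cite{KPZ} were devised; see Barab\'asi and Stanley \cite{BS}. On a one-dimensional substrate the theory has a deterministic part and a random part. The deterministic part supposes that a surface of slope $u$ rises at a velocity $v(u)$ which is smooth and has non-zero curvature. The random part then predicts that the width of the interface grows like $t^{1/3}$, and that heights at distance $n$ differ by about $n^{1/2}$.

Neither part has been established. Sepp\"al\"ainen \cite{Sepp} proved that the cluster grown from a seed has a concave limit shape, whose Legendre conjugate is $v$. His theorem leaves open whether the shape has facets or corners, and does not exclude a polygon. As for the random part, Penrose \cite{Pen} showed that the variance of the height is at least $c\log t$, and Sudijono \cite{Sud} recently showed that it is at most $Ct$.

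Our main result is that the limit shape has no facets and no corners (Theorem \ref{thshape}). On the way we raise the lower bound on the variance from $\log t$ to $t^{1/2}/(\log t)^C$, and we prove the predicted upper bound on the roughness exponent. We do {\em not} prove that the growth exponent of the flat interface is $1/3$. We show that it is at least $1/4$, and that it is at most $1/3$ if $v(u)-v(0)=O(u^2)$.

The feature of BD which causes most difficulty is the presence of cliffs. A single particle may raise a column by an arbitrary amount, and a cliff can travel sideways and absorb other cliffs. So there is no a priori bound on the gradient of the surface, and none on the effect of one particle. We therefore argue in the following order. First we bound the width from below by a method which is insensitive to cliffs. From this we deduce that $v$ is differentiable. Differentiability is then used to rule out large cliffs, which permits upper bounds on the fluctuations. Comparing the upper and lower bounds gives strict convexity of $v$.

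For percolation models with independent weights the corresponding questions have seen much recent progress. Strict convexity and differentiability for planar exponential first passage percolation are proved in \cite{OAI}, and differentiability for the corner growth model by Janjigian {\em et al.} \cite{JRS}. Qian \cite{Qian} uses diffusive bounds and an insertion argument for last passage percolation with uniform weights, following unpublished drafts, and Spece \cite{Spe} reports an unrefereed draft which claims uniform curvature in planar first passage percolation. These works concern other models, and we use none of their results. Our main tool, the insertion of a column along an interface, goes back to the proof that spreading out the initial set helps the contact process to survive (Liggett \cite{Lig}, Theorem VI.1.9). We also use the path representation of \cite{Pen}, the martingale of Aldous \cite{Ald} as applied to BD in \cite{Sud}, and the path crossing argument of Alm and Wierman \cite{AW}. Playing the variance off against the wandering of optimal paths is due to Newman and Piza \cite{NP}, and working at well-chosen scales is a device of Basu {\em et al.} \cite{BSS}.

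\section{Lattice ballistic deposition with a tilt}

Fix $b\in\R$. Each site $x\in\Z$ carries an independent Poisson clock of unit rate. When the clock at $x$ rings, the height $\xi(x)$ is replaced by
\begin{equation}\label{rule}
\max\{\xi(x)+1,\ \xi(x-1)+b,\ \xi(x+1)+b\}.
\end{equation}
The nearest neighbour model is the case $b=0$, and the next-nearest neighbour model is $b=1$. Let $\xi^u_t$ be the surface at time $t$ started from $\xi_0^u(x)=ux$. We call $u$ the {\em tilt}. The process $\xi_t^u(x)-ux$ is itself BD from a flat substrate, with lateral displacements $b\pm u$. Thus our setting includes every displacement function of \cite{Pen} with neighbourhood $\{-1,0,1\}$.

We say that events indexed by $t$ hold {\em with overwhelming probability} (w.o.p.) if their complements have probability $O(t^{-k})$ for every $k$. A quantity of this size is called {\em negligible}. Such statements, and all constants, are uniform over tilts in a compact set.

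\begin{prop}\label{prvel}
There is an even, convex, $1$-Lipschitz function $v$, with $v(u)\geq\max(1,|u|+b)$, such that for each $\eta>0$ we have $|\xi^u_t(0)-v(u)t|\leq t^{1/2+\eta}$ w.o.p.
\end{prop}

Define the {\em limit shape} $g$ and the second difference $\omega$ by
$$
g(V):=\inf_{u\in\R}\,(v(u)-uV),\quad |V|\leq1;\qquad
\omega(u,\eps):=v(u+\eps)+v(u-\eps)-2v(u).
$$
For $b=0$, the function $g$ on $(-1,1)$ is the profile of the rescaled cluster in \cite{Sepp}. Our main result is as follows.

\begin{theo}\label{thshape}
(i) The velocity $v$ is continuously differentiable on $\R$. In particular $v'(0)=0$, so that $u_c:=\sup\{u:v'(u)<1\}$ lies in $(0,\infty]$.

(ii) The velocity is strictly convex on $(-u_c,u_c)$. More precisely, if $u_0<u_c$ and $\eta>0$, then for all small $\eps>0$,
$$
\omega(u,\eps)\geq\eps^{3+\eta},\qquad |u|\leq u_0 .
$$

(iii) The shape $g$ is strictly concave on $[-1,1]$ and continuously differentiable on $(-1,1)$. Its derivative is locally H\"older continuous of every order less than $1/2$.
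\end{theo}

We call a tilt {\em subcritical} if $|u|<u_c$. We do not know whether $u_c$ is finite; part (iii) holds in either case.

Define the {\em width} by $w_u(t):=(\Var\,\xi_t^u(0))^{1/2}$. By \cite{Pen}, this is the limit of the empirical width over a large substrate. The next result is used in the proofs of both (i) and (ii).

\begin{theo}\label{thlower}
For every $u\in\R$ there is a constant $C$ such that for all large $t$,
$$
w_u(t)\geq t^{1/4}(\log t)^{-C}.
$$
\end{theo}

For subcritical tilts we also have upper bounds.

\begin{theo}\label{thupper}
Let $u_0<u_c$ and $\eta>0$. Uniformly over $n\geq1$, $\eps\in(0,1]$ and $|u|+\eps\leq u_0$, we have w.o.p.
\begin{eqnarray}
|\xi^u_t(n)-\xi^u_t(0)-un|&\leq& t^\eta\, n^{1/2};\label{space}\\
|\xi_t^u(0)-v(u)t|&\leq& t^\eta\left(\sqrt{t\,\omega(u,\eps)/\eps}+1/\eps\right).\label{time}
\end{eqnarray}
\end{theo}

Taking $\eps=t^{-1/3}$ shows that $w_u(t)\leq t^{1/3+o(1)}$ at each subcritical $u$ with $\omega(u,\eps)=O(\eps^2)$. By convexity this covers almost every subcritical tilt, but we cannot show that it covers $u=0$.

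Chatterjee \cite{Cha} constructed a stationary law for the gradient of the surface, and conjectured that there are others. Theorem \ref{thshape} gives one for each subcritical tilt, together with convergence to it.

\begin{theo}\label{thconv}
If $|u|<u_c$, then as $t\to\infty$ the field $(\xi^u_t(x+1)-\xi^u_t(x))_{x\in\Z}$ converges in distribution. The limit is stationary for the dynamics, is ergodic under shifts of $\Z$, and has mean $u$.
\end{theo}

\section{Proofs for arbitrary tilt}

We let the clocks run for all real times. A {\em path} on $[r,t]$ is a right-continuous step function $\pi:[r,t]\to\Z$ which may jump, by $\pm1$, only when the clock at its current site rings. Each ring in $(r,t]$ at its current site contributes $1$ to its {\em height} $H(\pi)$ if it stays, and $b$ if it jumps. Let $K(r,x;t,y)$ be the greatest height of a path from $(r,x)$ to $(t,y)$, or $-\infty$ if there is none. Set
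$$
F^u_{r,t}(x):=\max_y\{K(r,x;t,y)+uy\},\qquad F^u_t:=F^u_{0,t}.
$$
A maximizing path is called a {\em $u$-geodesic}. As $r$ decreases from $t$, the function $F^u_{r,t}$ evolves by the rule (\ref{rule}). Hence $F^u_t$ has the same law as $\xi_t^u$, which is the duality of \cite{Pen}. We work with $F$ from now on, and use the following facts repeatedly.

First, the probability that some path from $(0,0)$ meets $m$ rings by time $t$ is at most $(3t)^m/m!$. So w.o.p.\ no such path meets more than $10t$ rings, and maximal heights and displacements have $k$th moments $O(t^k)$. We therefore ignore events of negligible probability when taking expectations.

Second, $F^u_{r,t}(x)$ does not decrease if $[r,t]$ is enlarged or if rings are added, since a path may stay where it is.

Third, two paths which exchange order must {\em meet}, that is, occupy the same site at the same time. They can then be spliced together.

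Finally, if a path $\pi$ from $(0,x)$ to $(t,y)$ has $H(\pi)+uy\geq F_t^u(x)-\Delta$, then using $\pi$ as a competitor at the tilts $u\pm\eps$ gives
\begin{equation}\label{endpoint}
\frac{F_t^u(x)-F_t^{u-\eps}(x)-\Delta}{\eps}\leq y\leq\frac{F_t^{u+\eps}(x)-F_t^u(x)+\Delta}{\eps}.
\end{equation}

For a profile $Z$, let $I_zZ$ be obtained by replacing $Z(z)$ by $Z(z)+1$, and $Z(z\pm1)$ by $\max\{Z(z\pm1),Z(z)+b\}$. A ring at $z$ acts on $K(0,x;r,\cdot)$ by $I_z$.

\begin{lemm}\label{leconc}
There is a number $v(u)\in[1,\infty)$ such that $EF_t^u(0)\leq v(u)t$ for all $t$, and such that for all $\eta>0$ and $k$, w.o.p.
$$
|F^u_{r,r+s}(x)-ux-v(u)s|\leq t^{1/2+\eta}\quad\mbox{for all } |r|,|x|\leq t^k,\ 0\leq s\leq t .
$$
\end{lemm}
{\em Proof.}
We may assume $\eta<1/2$. Let $\tau_n:=\inf\{s:F_s^u(0)\geq n\}$ and $\mu_n:=E\tau_n$. The constant path shows that $\mu_n\leq n+1$, and that $\tau_n\leq2n$ w.o.p.\ as $n\to\infty$. The first fact above gives $\mu_n\geq cn$.

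Following \cite{Ald,Sud}, let $\mu(Z)$ be the expected time remaining until $\tau_n$ when the Markov chain $K(0,0;s,\cdot)$ is in state $Z$. The maps $I_z$ preserve order and $I_zZ\geq Z$, so the numbers $\mu(Z)-\mu(I_zZ)$ are nonnegative. Before time $\tau_n$ they sum to $1$, by conditioning on the next ring. Hence the Doob martingale of $\tau_n$ has jumps bounded by $1$ and predictable quadratic variation at most $\tau_n$. Bernstein's inequality for martingales gives $|\tau_n-\mu_n|\leq n^{1/2+\eta}$ w.o.p.

Restarting from the maximizing site at time $\tau_n$ gives $\mu_{n+m}\leq\mu_n+\mu_m$. So $\mu_n/n$ converges to its infimum, which we call $1/v(u)$. Now put $c_0:=1+|b|+|u|$. A path along which the height plus $u$ times the displacement reaches $2n+c_0$ splits into two parts, on each of which this quantity gains at least $n$. Round down the starting time of the second part to an integer, and take a union bound over its starting point. This yields $\mu_{2n+c_0}\geq2\mu_n-3n^{1/2+\eta}$, and hence $\mu_{2n}\geq2\mu_n-4n^{1/2+\eta}$, for large $n$. By iteration, $\mu_n\leq n/v(u)+Cn^{1/2+\eta}$.

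Thus $|\tau_n-n/v(u)|\leq Cn^{1/2+\eta}$ w.o.p. Apply this for the integers $n\in[t^{1/2},Ct]$, from all starting points with integer coordinates. Since $\eta$ is arbitrary, monotonicity gives the stated bound. Finally, $EF^u_t(0)$ is superadditive in $t$, and so it is at most $v(u)t$.
\qed

\noindent{\em Proof of Proposition \ref{prvel}.}
The estimate is contained in Lemma \ref{leconc}. Convexity is inherited from $F_t^u(0)$, and evenness follows by reflection. All paths from the origin lie between the two which always jump to the left and always jump to the right. These have speed $1$, which gives both the Lipschitz bound and $v(u)\geq|u|+b$.
\qed

We now describe the insertion of a column. Fix $t$ and $u$, write $h_r:=F^u_{r,t}$, and set
$$
X_n:=h_0(n)-h_0(0)-un,\qquad\psi_n(c):=E(X_n+c)^+ .
$$
Since $EX_n=0$, for each integer $j\geq1$ we have
\begin{equation}\label{moments}
EX_{n+1}^{2j}-EX_n^{2j}=2j(2j-1)\int_\R c^{2j-2}\,(\psi_{n+1}(c)-\psi_n(c))\,dc .
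\end{equation}
Given $n\geq1$ and $a\in\R$, grow a profile from two seeds:
$$
Z_r(y):=\max\{K(0,0;r,y),\ a+K(0,n;r,y)\}.
$$
Define a {\em marker} $k_r$, with $k_0=0$, as follows. Suppose that the marker is at $k$ and the profile is $Z$. A ring at $k$ moves the marker to $k+1$ if $Z(k)+b>Z(k+1)$. A ring at $k+1$ moves it to $k-1$ if $Z(k+1)+b>Z(k)$. Nothing else moves it. Call a site $y$ {\em left} at time $r$ if $y\leq k_r$, and {\em right} otherwise. A site changes side only when it takes its value from the other side. So by induction over the rings, every finite value $Z_r(y)$ is attained by a path which is always left (starting from $0$) or always right (starting from $n$), according to the side of $y$.

Construct a second system of clocks using an independent {\em spare} clock. At time $r$, a site $y\leq k_{r-}$ uses the original clock of $y$, the site $k_{r-}+1$ uses the spare clock, and a site $y>k_{r-}+1$ uses the original clock of $y-1$. This assignment is predictable and one-to-one. The new clocks therefore have unit rate and no common jumps, so they are independent Poisson processes with respect to the joint filtration $({\cal F}_r)$. Let $h'_r$ be the analogue of $h_r$ for the second system, and put
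$$
G:=\max\{h_0'(0),\ h_0'(n+1)+a-u\}-\max\{h_0(0),\ h_0(n)+a\}.
$$
A path which is always left is a path of the same height in the second system. The same holds for a path which is always right, once it is shifted by $+1$. Hence
\begin{equation}\label{gain}
G\geq0,\qquad EG=\psi_{n+1}(a+un)-\psi_n(a+un).
\end{equation}

Let $p_n$ be the probability that some $u$-geodesic on $[0,t]$ from $0$ meets some $u$-geodesic from $n$.

\begin{lemm}\label{lemeet}
For large $t$ we have $\sum_{n\geq1}p_n\leq(\log t)^C(w_u(t)^2+1)$.
\end{lemm}
{\em Proof.}
The terms with $n>20t$ have a negligible sum, so let $n\leq20t$. Take $a\notin\Z+b\Z$, and let $E_a$ be the event that two such geodesics meet and
$$
0<h_0(n)+a-h_0(0)<1.
$$
Note that $\int P[E_a]\,da=p_n$.

On $E_a$, the geodesic $\gamma$ from $n$ is optimal for the two seeds together. So $Z_r(\gamma(r))\in a+\Z+b\Z$ for all $r$, and $\gamma$ is always right. Let $\pi$ follow the geodesic from $0$ until the meeting, and $\gamma$ afterwards. Then $\pi$ is a geodesic from $0$ which starts left and ends right. Let $r$ be the last time at which it changes side. This change is caused by a ring at $k_{r-}$ or $k_{r-}+1$, and we have $\pi(r-)=k_{r-}$ and $\pi(r)=k_r+1$.

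Fix an integer $m\geq3+|b|+|u|$, and put $\delta:=1/(4\log^2t)$. Suppose that
\begin{enumerate}
\item[(a)] $r+\delta\leq t$, and the original clocks at $k_r$ and $k_r+1$ are silent in $(r,r+\delta]$;
\item[(b)] the spare clock rings exactly $m$ times in $(r,r+\delta]$.
\end{enumerate}
Consider the following path in the second system. Before time $r$ it is a left path attaining $Z_{r-}(\pi(r-))$, and at time $r$ it does what $\pi$ does. It is then in the spare column. It stays there for $m-1$ rings, jumps right at the $m$th, and thereafter follows $\pi+1$. This shows that $h'_0(0)\geq h_0(0)+(m-1)+b+u$, and so $G\geq1$.

Given the original clocks, (b) has probability at least $c\delta^m$. To deal with (a), cut $[0,t]$ into intervals with lengths in $[1/2,1]$. Link two rings of the same interval if their sites are at most $2$ apart, and call the connected classes {\em groups}. Two consecutive silent sites end a group, so w.o.p.\ every group meeting $[-100t,100t]$ has at most $\log^2t$ rings. Call this event $\Omega_0$.

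Let $\cal G$ record, for each interval, the number of rings at each site and the order of the rings within each group. Different groups update disjoint sets of sites. During one interval a path is affected by at most one group, and so is the marker. If the path changes side in that interval, only one group is involved. So, identifying rings by group and rank, $E_a$ and $\Omega_0$ are $\cal G$-measurable, and $\pi$ and the ring at time $r$ can be chosen $\cal G$-measurably. Given $\cal G$, the times in a group of $N$ rings are uniform order statistics. Hence the spacing which follows a specified ring, up to the next ring of the group or the end of the interval, exceeds $\delta$ with probability at least $(1-2\delta)^N$. On $\Omega_0$ this is at least $1/2$. Any rings at $k_r$ or $k_r+1$ in the same interval belong to this group, so (a) has conditional probability at least $1/2$.

It follows that $EG\geq c\delta^mP[E_a\cap\Omega_0]$. Integrating over $a$, and using (\ref{gain}) and (\ref{moments}) with $j=1$, we get
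$$
EX_{n+1}^2-EX_n^2\geq c\delta^m(p_n-P[\Omega_0^c]).
$$
Now sum over $n$, and use $EX_n^2\leq4w_u(t)^2$.
\qed

We shall need the van den Berg--Kesten inequality for Poisson processes \cite{vdB}. It says that for increasing events $A$ and $B$, the probability that the configuration contains two disjoint finite subsets, one in $A$ and the other in $B$, is at most $P[A]P[B]$. Apply this to the events $A_x(c):=\{h_0(x)-ux\geq c\}$. Paths which do not meet use different rings, so
\begin{equation}\label{BK}
P[A_0(c)\cap A_n(c)]\leq P[A_0(c)]^2+p_n .
\end{equation}

\noindent{\em Proof of Theorem \ref{thlower}.}
Write $w=w_u(t)$. By Chebyshev's inequality we can choose $c$ such that
$$
\rho:=P[c-1\leq h_0(0)<c]\geq\frac1{6(w+1)} .
$$
Let $Q$ be the number of $x\in\{1,\ldots,m\}$ for which $A_x(c)$ occurs. By (\ref{BK}), $\Var\,Q\leq m(1+2\sum_np_n)$. Let $N$ be the number of rings in $[0,t]$ at the sites of $[-m,2m]$. By the Mecke formula, $\Cov(1_{A_x(c)},N)$ is the expected length of the set of positions in this box at which an added ring changes $1_{A_x(c)}$ from $0$ to $1$. A ring added on a geodesic from $x$ raises $h_0(x)$ by at least $1$. Hence $\Cov(Q,N)\geq mt(\rho-o(1))$ as $m\to\infty$. Since $\Var\,N=(3m+1)t$, the Cauchy--Schwarz inequality gives
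$$
1+2\sum_np_n\geq t\rho^2/3 .
$$
Together with Lemma \ref{lemeet}, this yields $(w+1)^4\geq t(\log t)^{-C}$.
\qed

Next we prepare the proof that $v$ is differentiable. The following is a simple form of the greedy lattice animal bound (compare Martin \cite{Mar}).

\begin{lemm}\label{legreedy}
Let $Y_{i,j}\geq0$, for $0\leq i<N$ and $j\in\Z$, be random variables whose rows $(Y_{i,j})_{j\in\Z}$ are independent. Let $\Gamma$ be the maximum of $\sum_iY_{i,j_i}$ over sequences with $|j_0|+\sum_{i\geq1}|j_i-j_{i-1}|\leq20N$. If the $Y_{i,j}$ are indicators of events of probability at most $q$, then $E\Gamma\leq CN\sqrt q$. In general, $E\Gamma\leq CN\sup_{i,j}\|Y_{i,j}\|_3$.
\end{lemm}
{\em Proof.}
For indicators, choose $m$ rows and the positions in these rows. This gives
$$
P[\Gamma\geq m]\leq\binom Nm2^m\binom{20N+m}{m}q^m\leq(CN^2q/m^2)^m .
$$
So $P[\Gamma\geq m]\leq\min(1,CN^2q/m^2)$, and we sum over $m$. In general, normalize the supremum to be $1$, and use $Y\leq1+\sum_{l\geq0}2^{l+1}1\{Y\geq2^l\}$.
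\qed

For the rest of this section we suppose, for a contradiction, that at some fixed tilt $u$ the one-sided derivatives of $v$ satisfy $V_-<V_+$. Choose $V_1,V_2$ with $V_-<V_1<V_2<V_+$. Constants may now depend on these numbers. Define the {\em score} of a path on $[r,r']$ by
$$
S(\pi):=H(\pi)+u(\pi(r')-\pi(r))-v(u)(r'-r),
$$
and put $\hat F_s:=F_s^u(0)-v(u)s$, so that $E\hat F_s\leq0$.

The idea is as follows. In the extreme direction $V_+$, thin tubes contain nearly optimal paths. A path in a direction near $V_-$ crosses two such tubes quickly and cheaply, and can then follow the better one. Since $E\hat F_s\leq0$, this choice cannot bring any gain, so scores cannot fluctuate. That contradicts Theorem \ref{thlower}.

Let $U_t$ be the supremum of the scores of paths on subintervals of $[0,t]$ which start in $[-t,t]$. Among the paths on $[0,t]$ from $0$ with $\pi(t)\geq V_2t$, call one of greatest score the {\em right connector}. Let $D_t^+$ be the negative part of its score, truncated at $t$ (and equal to $t$ if there is no such path). Define the {\em left connector} and $D_t^-$ in the same way, using the condition $\pi(t)\leq V_1t$. Set
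$$
p:=24,\qquad\sigma(t):=\|U_t\|_p+\|D_t^+\|_p+\|D_t^-\|_p .
$$
Let $\gamma$ be a geodesic on $[0,t]$ from $0$ for the tilt $u+t^{-0.45}$. By Lemma \ref{leconc} with $\eta=0.01$, and (\ref{endpoint}), w.o.p.
\begin{equation}\label{longpath}
S(\gamma)\geq-t^{0.56},\qquad\gamma(t)\geq V_+t-t^{0.97}.
\end{equation}
There is a similar path in the direction $V_-$. So w.o.p.\ the connectors exist and the truncation has no effect. Also $U_t\leq t^{0.51}$ w.o.p., and always $-v(u)D_t^+\leq\hat F_t\leq U_t$. By these bounds and Theorem \ref{thlower}, for large $t$,
\begin{equation}\label{sigma}
t^{1/5}\leq\sigma(t)\leq t^{3/5}.
\end{equation}

\begin{lemm}\label{letube}
There is a constant $C_1$ with the following property. For each $\eps>0$, with probability tending to $1$ as the integer $T\to\infty$, there is a path $\pi$ on $[0,T]$ with $S(\pi)\geq-C_1\sigma(T)$ and $\sup_r|\pi(r)-V_+r|\leq\eps T$. The same holds for $V_-$.
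\end{lemm}
{\em Proof.}
We treat $V_+$. Let $q(\eps,T)$ be the probability in question. A tube contains as many disjoint thinner tubes as we please, and these use independent rings. So it suffices to show that $\liminf_Tq(3\eps,T)\geq c$, with $c>0$ independent of $\eps$.

Choose $\theta>0$ so small that
$$
\kappa:=\theta^{-1}(v(u+\theta)-v(u))-V_+\leq\eps/20,
$$
and let $S'$ denote the score for the tilt $u+\theta$. Take $T$ large, and then $N$ much larger. Let $\gamma$ be the path in (\ref{longpath}) with $t=NT$, so that $S(\gamma)\geq-N$. Cut it into $N$ blocks of duration $T$.

Let $Y_{i,j}$ be the supremum of $S$ over all subpaths of paths on $[iT,(i+1)T]$ which start in $[jT,(j+1)T)$. Define $Y'_{i,j}$ likewise using $S'$. W.o.p., $Y_{i,j}$ is at most the maximum of a bounded number of translates of $U_T$. Hence $\|Y_{i,j}\|_3\leq C\sigma(T)$, and by Lemma \ref{leconc}, $\|Y'_{i,j}\|_3\leq T^{3/5}$. Put $j_i:=\lfloor\gamma(iT)/T\rfloor$. By Lemma \ref{legreedy} and Markov's inequality, with probability at least $1/2$ we have (\ref{longpath}) together with
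\begin{equation}\label{sums}
\sum_iY_{i,j_i}\leq C_2N\sigma(T),\qquad\sum_iY'_{i,j_i}\leq C_2NT^{3/5},
\end{equation}
where $C_2$ does not depend on $\eps$. We work on this event.

The negative parts of the scores of the blocks sum to at most $C_2N\sigma(T)+N$. So with $C_1:=4(C_2+1)$, at most $N/4$ blocks have score below $-C_1\sigma(T)$.

Next we show that most blocks are nearly straight. Let $d_i$ be the supremum of $|\gamma(r)-\gamma(iT)-V_+(r-iT)|$ over the $i$th block. Cut the block in two at a time where this quantity is at least $d_i/2$. For any one of the resulting $2N$ pieces, let $s$ be its duration, and let $d$ be its displacement minus $V_+s$. Its two scores satisfy $S'=S+\theta d-\theta\kappa s$, so that
$$
d^+\leq\kappa s+((S')^++S^-)/\theta .
$$
Summing over the pieces, and using (\ref{sums}) and $\sum S^-\leq\sum S^++N$, we get $\sum d^+\leq\kappa NT+CNT^{3/5}/\theta$. Also $\sum d\geq-(NT)^{0.97}$ by (\ref{longpath}). Hence for large $T$,
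$$
\sum_id_i\leq2\sum|d|\leq\eps NT/4 .
$$

Thus at least $N/2$ blocks have both $d_i\leq\eps T$ and score at least $-C_1\sigma(T)$. The sequence $l_i:=\lfloor(\gamma(iT)-V_+iT)/(\eps T)\rfloor$ has $l_0=0$ and total variation at most $2N$. Apply Lemma \ref{legreedy} to the events that some path on $[iT,(i+1)T]$ has score at least $-C_1\sigma(T)$ and stays within $2\eps T$ of the line $V_+r+l\eps T$. This gives $N/4\leq CN\sqrt{q(3\eps,T)}$, as required.
\qed

\noindent{\em Proof of Theorem \ref{thshape}(i).}
By a {\em dyadic} number we mean an integer power of $2$. Put $\phi(x):=\max(x^{1/6},x^{2/3})$, so that $\phi(xy)\leq\phi(x)\phi(y)$. For a large dyadic $t_0$, choose a dyadic $t\geq1$ which maximizes $\sigma(t)/\phi(t/t_0)$. By (\ref{sigma}) such a $t$ exists, and it tends to infinity with $t_0$. It satisfies
\begin{equation}\label{regular}
\sigma(\lambda t)\leq\phi(\lambda)\sigma(t)\qquad\mbox{for all dyadic }\lambda\geq1/t .
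\end{equation}
We let $t\to\infty$ along these values, and write $\sigma=\sigma(t)$. For $s\leq t$, concatenate geodesics whose durations are given by the binary expansion of $\lfloor s\rfloor$. Together with (\ref{regular}) and $\hat F_s\leq U_t$, this gives $\|\hat F_s\|_p\leq C\sigma$.

\medskip
{\em Step 1: for fixed $\alpha\in(0,1]$ we have $E|\hat F_{\alpha t}|=o(\sigma)$, and $D^\pm_t/\sigma\to0$ in probability.}
Put $s:=\alpha t$. Fix a small dyadic $\lambda<\alpha$ and a large dyadic $M$, and put $T:=Mt$ and $\delta:=(V_+-V_1)\lambda/10$. Apply Lemma \ref{letube} with $\eps=\delta/(2M)$, choosing the path as a function of the rings in the tube. Cut it into $\lfloor T/s\rfloor\geq M$ pieces of duration $s$, and a remainder. The positive part of the score of the remainder has mean at most $C\sigma(T)$. So there is a deterministic index for which the score $A$ of the corresponding piece satisfies
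$$
EA\geq-C\sigma(T)/M\geq-CM^{-1/3}\sigma .
$$
Here we set $A=0$ if the tube contains no suitable path.

Translate the whole construction so that this piece is defined on $[0,s]$ and stays within $\delta t$ of the line $V_+r-2\delta t$. Take a second translate around the line $V_+r-5\delta t$, with score $A'$. The two tubes are disjoint, so $A$ and $A'$ are independent and identically distributed.

The left connector on $[0,\lambda t]$ starts to the right of both tubes and ends to the left of both. So with probability tending to $1$, it meets both pieces. Follow it until it meets one of them, and follow that piece afterwards. The two discarded parts lie in the time interval $[0,\lambda t]$, and their scores are w.o.p.\ bounded by the maximum of a bounded number of translates of $U_{\lambda t}$. By (\ref{regular}), the two spliced paths therefore have scores at least $A-R$ and $A'-R$, where $R\geq0$ and $ER\leq C\lambda^{1/6}\sigma$.

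On the exceptional event we enlarge $R$ by $|\hat F_s|+U_t$, which adds $o(\sigma)$ to its mean. Then $\hat F_s\geq\max(A,A')-R$ always, and so
$$
0\geq E\hat F_s\geq EA+\tfrac12E|A-A'|-ER .
$$
It follows that $|EA|$ and $E|A-A'|$ are both at most $C(M^{-1/3}+\lambda^{1/6})\sigma$ for large $t$. By independence a bound of the same form holds for $E|A|$, and hence also for $E|\hat F_s|\leq2E\hat F_s^-\leq2E|A|+2ER$. Since $M$ and $\lambda$ are arbitrary, $E|\hat F_s|=o(\sigma)$.

When $\alpha=1$ and $\lambda$ is small, the spliced path ends to the right of $V_2t$. So $D_t^+\leq|A|+R$ with probability tending to $1$, and $D_t^+/\sigma\to0$ in probability. For $D_t^-$, use tubes in the direction $V_-$ and the right connector.

\medskip
{\em Step 2: $U_t/\sigma\to0$ in probability.}
Fix a small dyadic $\lambda$, and put $\ell:=\lfloor(V_2-V_1)\lambda t/2\rfloor$. Consider the grid of points $(i\lambda t,j\ell)$ with $0\leq i<1/\lambda$ and $|j\ell|\leq30t$. Let $\Xi$ be the maximum of the translates of $U_{\lambda t}$ and $D^\pm_{\lambda t}$ to the grid points. There are $O(\lambda^{-2})$ of them, so by (\ref{regular}),
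$$
\|\Xi\|_p\leq C\lambda^{-2/p}\lambda^{1/6}\sigma=C\lambda^{1/12}\sigma .
$$
Take a path as in the definition of $U_t$, and trim its two ends to times which are multiples of $\lambda t$. This lowers its score by at most $2\Xi$. If anything remains, it starts between two neighbouring grid points. The right connector from the left one and the left connector from the right one exchange order within time $\lambda t$. So the path meets one of them in that time, and splicing costs at most a further $3\Xi$.

Thus w.o.p.\ $U_t$ is at most $5\Xi$ plus the maximum of a bounded number of translates of the variables $|\hat F_{i\lambda t}|$, $1\leq i\leq1/\lambda$. By Step 1, $\limsup EU_t/\sigma\leq C\lambda^{1/12}$, and $\lambda$ is arbitrary.

\medskip
{\em Step 3: passing to the $p$th moment.}
Let $X$ be any one of $U_t,D_t^+,D_t^-$, and fix a small dyadic $\lambda$. Then w.o.p.\ $X\leq\sum_{i<1/\lambda}\zeta_i$, where the $\zeta_i$ are independent and nonnegative, and
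$$
\sum_iE\zeta_i^p\leq C\lambda^{-2}\lambda^{p/6}\sigma^p=C\lambda^2\sigma^p .
$$
Indeed, for $U_t$ we take $\zeta_i$ to be the maximum of the translates of $U_{\lambda t}$ in the $i$th row of the grid. For $D_t^\pm$ we concatenate connectors of duration $\lambda t$, and obtain independent copies of $D_{\lambda t}^\pm$.

Put $\zeta_i':=\zeta_i1\{\zeta_i>\sigma\}$. Then $\sum_iE\zeta'_i\leq C\lambda^2\sigma$, so Rosenthal's inequality gives $\|\sum_i\zeta_i'\|_p\leq C\lambda^{1/12}\sigma$. Consequently
$$
\|X\|_p\leq\|\min(X,\sigma/\lambda)\|_p+C\lambda^{1/12}\sigma+1 .
$$
The first term on the right is $o(\sigma)$ by Steps 1 and 2. Summing over the three choices of $X$ gives $\sigma\leq(C\lambda^{1/12}+o(1))\sigma$, which is false for small $\lambda$. So $v$ is differentiable everywhere, and being convex it is $C^1$.
\qed

\section{Proofs for subcritical tilt}

Throughout this section we fix $u_0\in(0,u_c)$ and assume $|u|\leq u_0$. We first use the continuity of $v'$ to exclude large cliffs.

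\begin{lemm}\label{legrad}
For each $\eta>0$, uniformly over $s\leq t$, w.o.p.\ $|F^u_s(1)-F^u_s(0)-u|\leq t^\eta$.
\end{lemm}
{\em Proof.}
For $u_1\in[u_0,u_c)$ and $\theta>0$, let ${\cal L}(u_1,\theta)$ be the statement that, uniformly over $s\leq t$ and $x<y$, w.o.p.
$$
F^u_s(y)-F^u_s(x)\leq u_1(y-x)+t^\theta .
$$
Lemma \ref{leconc} gives ${\cal L}(u_0,0.6)$. We show that ${\cal L}(u_1,\theta)$ implies ${\cal L}(u_3,0.6\,\theta)$ for some $u_3<u_c$. Finitely many such steps, together with reflection, prove the lemma.

Since $v'$ is continuous and tends to $1$ at $u_c$, while $v'(u_1)<1$, we can choose $u_1<u_2<u_3<u_c$ with $v'(u_2)>v'(u_1)$. Put $\ell:=t^{1.1\theta}$. If $s\leq\ell$, the required bound follows from Lemma \ref{leconc} with $\ell$ in place of $t$. If $y-x\geq t$, it follows from that lemma as it stands. So assume $s>\ell$ and $y-x<t$.

Let $z$ be the position at time $\ell$ of a $u$-geodesic on $[0,s]$ from $y$. Let $z'$ be the endpoint of a $u_1$-geodesic on $[0,\ell]$ from $y$. Then
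$$
K(0,y;\ell,z)+F^u_{\ell,s}(z)\geq K(0,y;\ell,z')+F^u_{\ell,s}(z').
$$
If $z>z'$, then applying ${\cal L}(u_1,\theta)$ to $F^u_{\ell,s}$, with a union bound, gives
$$
K(0,y;\ell,z)+u_1z\geq F_\ell^{u_1}(y)-t^\theta .
$$
Since $t^\theta=o(\ell)$, (\ref{endpoint}) and Lemma \ref{leconc} show that in either case $z-y\leq(v'(u_1)+o(1))\ell$ w.o.p. Similarly, a $u_2$-geodesic on $[0,\ell]$ has displacement at least $(v'(u_2)-o(1))\ell$.

So there is a constant $c>0$ such that if $y-x\leq c\ell$, then w.o.p.\ the $u_2$-geodesic from $x$ meets the $u$-geodesic from $y$. Exchanging their initial parts gives
\begin{equation}\label{cross}
F^u_s(y)-F^u_s(x)\leq F^{u_2}_\ell(y)-F^{u_2}_\ell(x).
\end{equation}
The right side is w.o.p.\ at most $u_2(y-x)+2\ell^{0.51}$, and $2\ell^{0.51}\leq t^{0.6\theta}$. For larger $y-x$, add these bounds over consecutive intervals of length $\lfloor c\ell\rfloor$. The accumulated errors are absorbed by raising $u_2$ to $u_3$.
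\qed

We return to the insertion of a column, and bound the gain $G$ from above.

\begin{lemm}\label{legain}
Let $\eta>0$ and $\kappa:=t^\eta$. Uniformly over $1\leq n\leq t$ and $c\in\R$, up to a negligible additive error,
$$
\psi_{n+1}(c)-\psi_n(c)\leq2E(\kappa-|X_n+c|)^+ .
$$
\end{lemm}
{\em Proof.}
Use the coupling of (\ref{gain}) with $a=c-un$. For a function $f$ on $\Z$, put
$$
L_r(f):=\max_{y\leq k_r}(Z_r(y)+f(y)),\qquad R_r(f):=\max_{y>k_r}(Z_r(y)+f(y)),
$$
and let $\tilde f(y):=f(y+1)-u$. The process $\max\{L_r(h'_r),R_r(\tilde h'_r)\}$ starts at the first maximum in the definition of $G$, and at time $t$ it equals the second. So $G$ is its total decrease. We shall compare this with the total decrease of
$$
\Phi_r:=(\kappa-|L_r(h_r)-R_r(h_r)|)^+,
$$
which involves the original system only. Note that $\Phi_0=(\kappa-|X_n+c|)^+$.

The four maxima just used change only when the original clock at one of the two sites $z\in\{k_{r-},k_{r-}+1\}$ rings. Consider such a time $r$. Let $J_zf$ be the result of applying the rule (\ref{rule}) to $f$ at $z$, and put
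$$
L^-(f):=L_{r-}(J_zf),\quad L^+(f):=L_r(f),\quad R^-(f):=R_{r-}(J_zf),\quad R^+(f):=R_r(f).
$$
Every value of $Z_r$ is inherited from the same side of the marker. Also $\max(I_zZ+f)=\max(Z+J_zf)$. Therefore
$$
L^+\leq L^-,\qquad R^+\leq R^-,\qquad\max(L^+,R^+)=\max(L^-,R^-)=:M .
$$
It follows that
$$
\Delta(f):=(\kappa-|L^-(f)-R^-(f)|)^+-(\kappa-|L^+(f)-R^+(f)|)^+\geq0 .
$$
The decrease of $\Phi$ at time $r$ is $\Delta(h_r)$. By the construction of the second system, the contribution of time $r$ to $G$ is
$$
\Delta':=\max\{L^-(f),R^-(\tilde f)\}-\max\{L^+(f),R^+(\tilde f)\},\qquad f=h'_r .
$$

We claim that $\Delta'\leq\Delta(f)+\Delta(\tilde f)$, provided that $|f-\tilde f|\leq\kappa$ wherever $Z_r$ is finite. Suppose that $\Delta'>0$ and that $L^-(f)\geq R^-(\tilde f)$. Then $L^+(f)<L^-(f)\leq M(f)$, so that $R^+(f)=R^-(f)=M(f)$. Hence $R^+(\tilde f)\geq M(f)-\kappa$, and
$$
0<\Delta'\leq L^-(f)-\max\{L^+(f),M(f)-\kappa\}=\Delta(f).
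$$
If instead $R^-(\tilde f)>L^-(f)$, the same argument gives $\Delta'\leq\Delta(\tilde f)$. This proves the claim. The argument also shows that $\Delta'$ never exceeds the maximum of $|f-\tilde f|$ over the sites where $Z_r$ is finite.

The successive times $r$ are stopping times, and their expected number is $2t$. The functional $\Delta(\cdot)$ is ${\cal F}_r$-measurable. Given ${\cal F}_r$, each of $h_r$, $h'_r$ and $\tilde h'_r$ has the law of $F^u_{t-r}$. By Lemma \ref{legrad}, the times at which the proviso fails contribute a negligible amount to $EG$. So up to a negligible error,
$$
EG\leq2E\sum_r\Delta(h_r)\leq2E\Phi_0 .
$$
By (\ref{gain}) this is the assertion.
\qed

\noindent{\em Proof of Theorem \ref{thupper}.}
For $n\geq t$, (\ref{space}) follows from Lemma \ref{leconc}. For $n\leq t$, substitute Lemma \ref{legain} into (\ref{moments}). The range $|c|>t^2$ makes a negligible contribution, because $\psi_{n+1}(c)-\psi_n(c)\leq E(|X_{n+1}|-|c|)^+$. We obtain
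$$
EX_{n+1}^{2j}-EX_n^{2j}\leq C_j\kappa^2E(|X_n|+\kappa)^{2j-2}+1 .
$$
Also $EX_1^{2j}\leq\kappa^{2j}+1$ by Lemma \ref{legrad}. By induction on $j$, $EX_n^{2j}\leq C_j(\kappa^2n)^j$. Since $j$ and $\eta$ are arbitrary, (\ref{space}) follows for all $|u|\leq u_0$.

To prove (\ref{time}), put $B_t:=\sqrt{t\omega(u,\eps)/\eps}+1/\eps$. Let ${\cal Q}(\rho,\theta)$ be the statement that, uniformly over $u$, $\eps$ and $|u'-u|\leq\rho\eps$, w.o.p.
$$
|F_t^{u'}(0)-v(u')t|\leq t^\theta B_t .
$$
Lemma \ref{leconc} gives ${\cal Q}(1,0.6)$. It suffices to show that for $\rho\leq1$ and $\theta\leq0.6$, ${\cal Q}(\rho,\theta)$ implies ${\cal Q}(\rho/2,0.6\,\theta)$.

Let $|u'-u|\leq\rho\eps/2$. In the rest of the proof, $F$, $X_n$ and $p_n$ refer to the tilt $u'$. By convexity, $\omega(u',\rho\eps/2)\leq\omega(u,\eps)$. So by (\ref{endpoint}), w.o.p.\ all $u'$-geodesics from $0$ end in a deterministic interval of length
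$$
\frac{t\omega(u,\eps)+4t^\theta B_t}{\rho\eps/2}\leq Ct^\theta B_t^2 .
$$
Let $n$ be the least integer exceeding the right side. Geodesics which meet can be continued to a common endpoint, so $p_n$ is negligible. By (\ref{space}), w.o.p.\ $|X_n|\leq x:=t^{0.55\theta}B_t$. Writing $q(c):=P[F_t(0)\geq c]$, we deduce from (\ref{BK}) that
$$
q(c+x)\leq q(c)^2+\nu\qquad\mbox{for all }c,
$$
where $\nu$ is negligible. Above the median this gives $q(c+x)\leq q(c)/2+\nu$. Below the median it gives $1-q(c)\leq\frac23(1-q(c+x)+\nu)$. Iterating each of these $\lceil\log^2t\rceil$ times, we find that w.o.p.
$$
|F_t(0)-EF_t(0)|\leq t^{0.56\theta}B_t .
$$

It remains to locate the mean. W.o.p.,
$$
F_{2t}(0)\leq F_t(0)+\max_{|y|\leq10t}\,(F_{t,2t}(y)-u'y),
$$
and so $EF_{2t}(0)\leq2EF_t(0)+2t^{0.56\theta}B_t$. Iterate this, using $B_{2t}\leq\sqrt2B_t$ and $0.56\,\theta<1/2$. The result is $0\leq v(u')t-EF_t(0)\leq Ct^{0.56\theta}B_t$, and ${\cal Q}(\rho/2,0.6\,\theta)$ follows.
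\qed

\noindent{\em Proof of Theorem \ref{thshape}(ii) and (iii).}
Suppose that $\omega(u,\eps)<\eps^{3+\eta}$, and take $t=\eps^{-4-\eta}$. Then $B_t\leq2/\eps=2t^{1/(4+\eta)}$. By (\ref{time}), applied with a slightly larger $u_0$, we get $w_u(t)\leq t^{1/(4+\eta)+o(1)}$ as $\eps\to0$, uniformly over $|u|\leq u_0$. For small $\eps$ this contradicts Theorem \ref{thlower}. This proves (ii).

For (iii), recall that $-u$ is a supergradient of $g$ at $V$ if and only if $V$ is a subgradient of $v$ at $u$. An interval on which $g$ is affine would therefore give a corner of $v$, contrary to (i). By Proposition \ref{prvel}, (i) and (ii), $v'$ is a homeomorphism from $(-u_c,u_c)$ onto $(-1,1)$. So $g$ is differentiable on $(-1,1)$, and $-g'$ is the inverse of this homeomorphism. The H\"older bound follows from $v'(u+\eps)-v'(u-\eps)\geq\omega(u,\eps)/\eps\geq\eps^{2+\eta}$.
\qed

\noindent{\em Proof of Theorem \ref{thconv}.}
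Write $\nabla f:=f(1)-f(0)$. Let $t\leq t'\leq2t$ and $\delta:=t^{-1/7}$. By Lemma \ref{leconc}, w.o.p.\ the restriction to $[0,t]$ of a $u$-geodesic on $[0,t']$ from $1$ is optimal to within $2t^{0.51}$. By (\ref{endpoint}), its position at time $t$ is at most
$$
\delta^{-1}\left(t(v(u+\delta)-v(u))+Ct^{0.51}\right),
$$
while a $(u+2\delta)$-geodesic on $[0,t]$ from $0$ ends at a position at least
$$
\delta^{-1}\left(t(v(u+2\delta)-v(u+\delta))-Ct^{0.51}\right).
$$
By Theorem \ref{thshape}(ii), $t\,\omega(u+\delta,\delta)\geq t^{0.55}$ for large $t$, so the two paths meet. As in (\ref{cross}), and by the symmetric argument, w.o.p.
$$
\nabla F_t^{u-2\delta}\leq\nabla F^u_{t'}\leq\nabla F_t^{u+2\delta}.
$$
This applies to $t'=t$ as well, and the outer terms have means $u\mp2\delta$. Hence $E|\nabla F^u_{t'}-\nabla F^u_t|\leq5t^{-1/7}$ for large $t$. Summing over dyadic scales, $\nabla F_t^u$ converges in $L^1$, and the limit has mean $u$.

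By translation, for each $r$ the gradient field of $F^u_{r,t}$ has a limit as $t\to\infty$, whose law does not depend on $r$. The limit is a shift-equivariant function of the independent clocks, so it is ergodic. Finally, $F^u_{0,t}$ is obtained from $F^u_{r,t}$ by running (\ref{rule}) for time $r$ with independent clocks. Each resulting height is a maximum over an almost surely finite set of sites which does not depend on $t$. So this relation passes to the limit, and the limiting law is stationary.
\qed

\end{document}
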